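\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\title[Categorification of Cyclotomic Hecke Algebras]{A Categorification of Cyclotomic Hecke Algebras and of Their Canonical Trace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C08; Secondary 20F55, 18N25}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Theorem]{Definition}
\newtheorem{ex}[Theorem]{Example}

\newcommand{\Span}[1]{\langle #1\rangle}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
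\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\mathbf s}
\newcommand{\br}{\mathbf r}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\tX}{\widetilde X}
\newcommand{\tC}{\widetilde C}
\newcommand{\tO}{\widetilde\Omega}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
The centraliser of a regular element of a finite Coxeter group, or of a coset of it, is a complex reflection group. Thirteen non-real exceptional groups arise in this way. We prove that folding the homotopy category of Soergel bimodules by the corresponding periodic braid produces a cyclotomic Hecke algebra of the centraliser, and that the canonical symmetrising trace of this algebra is a Lefschetz number on morphism spaces.
\end{abstract}

\maketitle

\section{Introduction}

The Iwahori--Hecke algebra of a finite Coxeter group $W$ is the Grothendieck ring of the \emph{Hecke category} $\cH$, the homotopy category of Soergel bimodules \cite{So}. This accounts for the basic features of the algebra. The standard basis comes from Rouquier complexes \cite{Ro}, and the symmetrising trace counts morphisms to the unit object \cite{LW}. The category exists whether or not $W$ is the Weyl group of a reductive group.

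In 1993, Brou\'e and Malle \cite{BM} introduced \emph{cyclotomic Hecke algebras} for complex reflection groups, and predicted that they govern the cohomology of Deligne--Lusztig varieties. In 1998, Brou\'e, Malle and Rouquier \cite{BMR} defined the generic Hecke algebra of every complex reflection group. The Spetses programme \cite{BMM} asks for objects of Lie type behind these algebras, and it started from two conjectures:
\begin{itemize}
\item the BMR freeness conjecture, whose proof was completed in 2017 (see \cite[Theorem 3.5]{BCCK});
\item the BMM symmetrising trace conjecture, which asks for a canonical symmetrising trace.
\end{itemize}
Among the non-real exceptional groups, the second conjecture was first checked for four groups by Malle and Michel \cite{MM}. In 2025, Chavli and Pfeiffer \cite{CP} obtained it for $G_4,\dots,G_{15}$ by computing Gram matrices. In 2026, Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP} completed its proof for all groups.

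These theorems show that the algebras behave as if they came from a category, but they do not provide one. The direct imitation of Soergel's construction gives a ring that is too large, already for cyclic groups \cite{GT}. There are categories that recover the Fourier matrices of cyclic groups \cite{BR}. However, we know of no categorification of the Hecke algebra of a non-real exceptional group.

In this paper we construct such a categorification. Let $\phi$ be a diagram automorphism of $W$, and let $\gamma\in W\phi$ have a regular eigenvector with eigenvalue $\zeta$. By a theorem of Springer \cite{Sp}, the centraliser $G=C_W(\gamma)$ is a complex reflection group. The element $\gamma$ lifts to a periodic braid, and conjugation by the Rouquier complex of this braid is a monoidal autoequivalence $\sigma$ of $\cH$. We consider pairs $(Y,f)$, where $f\colon\sigma(Y)\to Y$ is an isomorphism, and their \emph{folded Grothendieck ring} $K(\cH,\sigma)$ (Definition \ref{def:K}). It is an algebra over $\CC[q^{\pm1}]$, where $q$ is the grading shift. We prove the following:

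\begin{Theorem}\label{thm:intro}
The ring $K(\cH,\sigma)$ is a $\zeta$-cyclotomic Hecke algebra of $G$, in which the elements of the braid group of $G$ are the classes of their Rouquier complexes. Its canonical symmetrising trace is
\[
\tau([Y,f])=\det(1-q\gamma)\sum_{n,j\in\ZZ}(-1)^jq^n\,\Tr\bigl(\sigma^{-1}\mid\Hom_{\cH}(Y,\one(n)[j])\bigr).
\]
\end{Theorem}

The theorem applies to the following non-real groups (see Table \ref{t1}):
\begin{itemize}
\item in rank $2$, the groups $G_4,G_5$ of the tetrahedral family, $G_8,G_9,G_{10},G_{12}$ of the octahedral family, and $G_{16},G_{20},G_{22}$ of the icosahedral family;
\item in higher rank, the groups $G_{25}$, $G_{26}$, $G_{31}$ and $G_{32}$;
\item the series $G(m,1,n)$ and $G(2m,2,n)$.
\end{itemize}
For instance, the category of type $D_4$ yields the Hecke algebra of $G_4$ with parameters $1,q,q^2$. The category of type $E_8$ yields that of $G_{31}$ with parameters $1,q^2$, which is its generic algebra up to a change of variables.

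When $\gamma=\phi$ and $\zeta=1$, this is Lusztig's construction of quasi-split Hecke algebras \cite[Chapter 16]{Lu2}, studied for Soergel bimodules by Elias \cite{El}. In that case $\sigma$ permutes the indecomposable bimodules, and the fixed ones give a basis. Periodic braids and their centralisers entered Deligne--Lusztig theory through the work of Brou\'e and Michel \cite{BrMi} and of Digne and Michel \cite{DM}; see Eteve \cite{Et} for recent progress on their conjectures. That theory suggested our statement. It is not used in the proof, which also covers the non-crystallographic groups.

The difficulty is that in general $\sigma$ permutes neither the indecomposable bimodules nor the standard complexes. We therefore replace the standard complexes by a family of exceptional collections, depending on two regular complex vectors $x,y$. The collection is mutated as the $|W|$ complex numbers $\Span{x,wy}$ move in the plane. This way of attaching mutations to a moving configuration is borrowed from Dubrovin \cite{Du}, and the numbers $\Span{x,wy}$ are the exponents of the Bessel functions of \cite{Op}. The main step shows that the only monodromy of the family is tensoring with Rouquier complexes. It follows that, when $x$ and $y$ are $\zeta$-eigenvectors of $\gamma$, the functor $\sigma$ permutes the collection, with fixed members indexed by $G$. This gives a basis, the Hecke relations and a triangular Gram matrix.

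Our result has two limits. It concerns only those groups that are centralisers of regular elements, and it gives a one-parameter specialisation of their generic algebras. We compute the parameters for seven exceptional groups (Example \ref{ex}), but we do not compare them with the tables of \cite{BM} in general. The classification enters the proof only through Theorem \ref{thm:known}.

\section{Preliminaries}

\subsection{Complex reflection groups}\label{ss:groups}
Let $(W,S)$ be a finite Coxeter system acting by reflections on a Euclidean space, with fundamental chamber $C$. For a reflection $s$, let $\alpha_s$ be the linear form of norm $1$ that vanishes on its hyperplane and is positive on $C$. Let $V$ be the complexified space, with Hermitian product $\Span{x,y}$ linear in $x$. Let $\phi$ be a real orthogonal map of finite order, possibly trivial, that normalises $W$ and preserves $C$.

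Let $X\subset V$ be the complement of the reflecting hyperplanes, let $\tX$ be its universal cover, and fix a lift $\tC\subset\tX$ of $C$. We often use the same letter for a point of $\tX$ and its image in $V$. The lifts to $\tX$ of the elements of $W$ form the braid group $B$. Its Artin generator $\bs$ lifts $s\in S$, and takes $\tC$ to the chamber reached along a small half-circle on which $\alpha_s$ turns anticlockwise. The lifts of the elements of $W\Span\phi$ form the group $\widehat B=B\rtimes\Span\phi$. We write $\bar b\in W\Span\phi$ for the image of $b\in\widehat B$.

Multiplication by $\exp(2\pi\ii t)$ lifts to a flow $\rho_t$ on $\tX$, which commutes with $\widehat B$. The element $\bpi=\rho_1\in B$ is the \emph{full twist}. For $I\subseteq S$, we denote by $\bpi_I$ the full twist of the parabolic subgroup $B_I$.

Let $\zeta=\exp(2\pi\ii\theta)$ with $\theta\in\mathbb Q$. We fix a \emph{$\zeta$-regular} element $\gamma\in W\phi$. This means that $V_\zeta:=\ker(\gamma-\zeta)$ meets $X$. We set $G=C_W(\gamma)$ and $X_\zeta=V_\zeta\cap X$.

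\begin{Theorem}[\cite{Sp,LS}]
The group $G$ is the stabiliser of $V_\zeta$ in $W$, and it acts faithfully on $V_\zeta$ as a complex reflection group. The complement of its reflecting hyperplanes is $X_\zeta$.
\end{Theorem}

\begin{table}[ht]
\caption{The non-real exceptional centralisers}\label{t1}
\small
\setlength{\tabcolsep}{4pt}
\begin{tabular}{|c|ccccccccccccc|}
\hline
$G$&$G_4$&$G_5$&$G_8$&$G_9$&$G_{10}$&$G_{12}$&$G_{16}$&$G_{20}$&$G_{22}$&$G_{25}$&$G_{26}$&$G_{31}$&$G_{32}$\\
\hline
$W\phi$&${}^3D_4$&$F_4$&$F_4$&$E_8$&$E_8$&${}^2F_4$&$E_8$&$H_4$&$H_4$&$E_6$&$E_7$&$E_8$&$E_8$\\
order of $\zeta$&3&3&4&8&12&4&5&3&4&3&3&4&3\\
\hline
\end{tabular}
\end{table}

Fix a connected component $\tX_\zeta$ of the preimage of $X_\zeta$ in $\tX$. Let $\bga\in\widehat B$ be the lift of $\gamma$ that agrees with $\rho_\theta$ at one point of $\tX_\zeta$, and hence on all of it. We fix $d\geq1$ with $\gamma^d=1$. Then $\bga^d=\bpi^{d\theta}$, so $\bga$ is a \emph{periodic braid}.

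The braid group $B(G)=\pi_1(X_\zeta/G)$ maps to $B$, with image the stabiliser of $\tX_\zeta$. We use the same letter for an element $b\in B(G)$ and its image. The full twist of $B(G)$ maps to $\bpi$. Every $b\in B(G)$ commutes with $\bga$, because $b\bga$ and $\bga b$ lift the same map and agree on $\tX_\zeta$.

\subsection{Hecke algebras}
Let $r$ run over the distinguished reflections of $G$ up to conjugacy. Let $e_r$ be the order of $r$, and let $\br\in B(G)$ be a braided reflection above $r$. The \emph{generic Hecke algebra} $H(G)$ is the quotient of the group algebra of $B(G)$ over $\ZZ[u_{r,l}^{\pm1}]$ by the relations $\prod_{l=1}^{e_r}(\br-u_{r,l})=0$. We write $T_b$ for the image of $b$.

\begin{Theorem}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item $H(G)$ is free of rank $|G|$ \textup{(see \cite[Theorem 3.5]{BCCK})}.
\item The irreducible characters of $H(G)$ take values in $\CC[u_{r,l}^{\pm1/M}]$ for some $M\geq1$ \textup{\cite{Ma}}.
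\item $H(G)$ has a unique symmetrising trace $\tau$ that becomes the trace $g\mapsto\delta_{1g}$ of $\CC G$ under $u_{r,l}\mapsto\exp(2\pi\ii l/e_r)$, and that satisfies
\begin{equation}\label{eq:dual}
\tau(T_{b^{-1}})^*=\tau(T_{b\bpi})/\tau(T_{\bpi})\qquad\text{for all }b\in B(G),
\end{equation}
where $u_{r,l}^*=u_{r,l}^{-1}$ \textup{\cite{BMM,CCPP}}. It is called the \emph{canonical} trace.
\end{enumerate}
\end{Theorem}

Let $A=\CC[q^{\pm1}]$. On $A$, we let $*$ invert $q$ and conjugate the coefficients.

\begin{defi}[\cite{BM,BMM}]
A \emph{$\zeta$-cyclotomic Hecke algebra} of $G$ is a quotient of $A[B(G)]$ by relations $P_r(\br)=0$, where $P_r\in A[t]$ has the form
\[
P_r(t)=\prod_{l=1}^{e_r}\bigl(t-\exp(2\pi\ii l/e_r)\,(\zeta^{-1}q)^{m_{r,l}}\bigr),\qquad m_{r,l}\in\mathbb Q.
\]
\end{defi}

After adjoining a root of $\zeta^{-1}q$, such an algebra is a specialisation of $H(G)$. Its canonical trace is the specialisation of $\tau$.

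\subsection{The Hecke category}
Let $R=\CC[V]$, with the linear forms in degree $1$. The shift $(1)$ lowers degrees by one, and we write tensor products over $R$ by juxtaposition. For $w\in W\Span\phi$, let $R_w$ be the bimodule $Rw\subset R\rtimes W\Span\phi$.

\emph{Soergel bimodules} are the direct sums of shifts of summands of products of the bimodules $B_s=R\otimes_{R^s}R$, $s\in S$. Up to shift, the indecomposable ones are the $B_w$, $w\in W$. Their graded morphism spaces are free left $R$-modules of finite rank \cite{So}. Let $\cH$ be their bounded homotopy category, with unit $\one=R$. We set
\[
\Hom^\bullet(Y,Z)=\bigoplus_{n,j}\Hom(Y,Z(n)[j]),
\]
and regard it as an $R$-module by left multiplication. Subcategories are understood to be strictly full, triangulated and stable under grading shifts. We write $\Span{\cdots}$ for the subcategory generated by a family of objects.

Consider the complexes
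\[
F_{\bs}=[B_s(1)\to R(1)],\qquad F_{\bs^{-1}}=[R(-1)\to B_s],\qquad F_\phi=R_\phi,
\]
with $B_s$ in cohomological degree $0$. The maps are multiplication and $1\mapsto\alpha_s\otimes1+1\otimes\alpha_s$. Choosing a word for each $b\in\widehat B$, we obtain the \emph{Rouquier complex} $F_b$, and $F_aF_b$ is homotopy equivalent to $F_{ab}$ \cite{Ro}. In particular $F_b$ is invertible, so $\Hom^\bullet(F_b,F_b)=R$.

The cohomology of $F_b$ is $R_{\bar b}$, in degree $0$, and we fix such an identification. Endomorphisms of $F_b$ are determined by their effect on cohomology. This has two consequences. First, right multiplication by $h\in R$ on $F_b$ is homotopic to left multiplication by $\bar b(h)$. Secondly, there is a unique isomorphism $F_aF_b\cong F_{ab}$ in the homotopy category that induces the multiplication $R_{\bar a}R_{\bar b}\to R_{\bar a\bar b}$. These \emph{canonical} isomorphisms are associative.

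Let $\Delta_w$ and $\nabla_w$ be the complexes of the positive and the negative lift of a reduced word for $w\in W$. The three families $(\Delta_y)_{y\leq w}$, $(\nabla_y)_{y\leq w}$ and $(B_y)_{y\leq w}$ generate the same subcategory, where $\leq$ is the Bruhat order. By \cite{LW},
\begin{equation}\label{eq:LW}
\Hom^\bullet(\Delta_w,\nabla_{w'})=0\quad\text{for }w\neq w'.
\end{equation}
Hence $\Hom^\bullet(\Delta_w,\Delta_{w'})=0$ unless $w\leq w'$.

\subsection{Exceptional decompositions}\label{ss:mut}
An object $E$ is \emph{exceptional} if $R\to\Hom^\bullet(E,E)$ is an isomorphism. Rouquier complexes are exceptional, and tensoring with them preserves exceptional objects. An \emph{exceptional decomposition} is a sequence $(\cA_1,\dots,\cA_N)$ of subcategories, called \emph{pieces}, such that each is generated by an exceptional object, together they generate $\cH$, and $\Hom^\bullet(\cA_k,\cA_i)=0$ for $k>i$. Every object is then an iterated extension of functorial \emph{components} in the pieces.

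The Hom complexes of $\cH$ are bounded complexes of free $R$-modules of finite rank. So, for $E$ exceptional, the inclusion of $\Span E$ has both adjoints, given by the usual evaluation and coevaluation maps over $R$. Therefore the theory of mutations \cite{Bo,BK} applies. We recall what we need.

Two neighbouring pieces $(\cA,\cB)$ can be replaced by a unique pair $(\cB,\cA')$, or by a unique pair $(\cB',\cA)$, that generates the same subcategory and again gives an exceptional decomposition. These are the \emph{right} and \emph{left mutations}. Taking components gives $R$-linear equivalences $\cA\to\cA'$ and $\cB\to\cB'$. The two mutations are inverse to each other, they satisfy the braid relations, and they commute with tensoring by Rouquier complexes.

Suppose that a half twist changes consecutive pieces $(\cA_1,\dots,\cA_k)$ into $(\cB_1,\dots,\cB_k)$. Then, for all $i$,
\begin{equation}\label{eq:half}
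\begin{aligned}
\Span{\cB_1,\dots,\cB_i}&=\Span{\cA_{k-i+1},\dots,\cA_k}&&\text{if it consists of right mutations},\\
\Span{\cB_{i+1},\dots,\cB_k}&=\Span{\cA_1,\dots,\cA_{k-i}}&&\text{if it consists of left mutations}.
\end{aligned}
\end{equation}
Indeed, the half twist can be performed by moving the block on the right-hand side past the other block, which leaves it unchanged, and then mutating inside the two blocks.

\subsection{The folded Grothendieck ring}
We set $\sigma(Y)=F_{\bga}YF_{\bga^{-1}}$. This is a monoidal triangulated autoequivalence of $\cH$. An \emph{equivariant object} is a pair $(Y,f)$, where $f\colon\sigma(Y)\to Y$ is an isomorphism; we often omit $f$. Equivariant objects form a monoidal category. A distinguished triangle of equivariant objects is \emph{equivariant} if the three maps $f$ form a morphism of triangles. The next definition is modelled on \cite[Chapter 11]{Lu1}.

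\begin{defi}\label{def:K}
Let $K=K(\cH,\sigma)$ be the $\CC$-vector space generated by the isomorphism classes $[Y,f]$ of equivariant objects, subject to the relations
\begin{itemize}
\item $[Y,\mu f]=\mu[Y,f]$ for $\mu\in\CC^\times$;
\item $[Y]=[Y']+[Y'']$ for every equivariant triangle $Y'\to Y\to Y''\to Y'[1]$.
\end{itemize}
The tensor product and the rule $q[Y]=[Y(1)]$ make $K$ an $A$-algebra.
\end{defi}

For $b\in B(G)$, the canonical isomorphisms make $F_b$ equivariant. The map $b\mapsto T_b:=[F_b]$ is a homomorphism $B(G)\to K^\times$. For a $\sigma$-stable subcategory $\cT$, let $K[\cT]\subseteq K$ be the span of the classes of its equivariant objects.

\begin{lem}\label{lem:dev}
The following statements hold.
\begin{enumerate}
\item If $\cT',\cT''$ are $\sigma$-stable and $\Hom^\bullet(\cT'',\cT')=0$, then the components of an equivariant object of $\Span{\cT',\cT''}$ are equivariant, and its class is the sum of their classes.
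\item If $\cT$ is a direct sum of $k>1$ mutually orthogonal subcategories that $\sigma$ permutes cyclically, then $K[\cT]=0$.
\item If $E$ is exceptional and equivariant, then $K[\Span E]=A[E]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a triangle $Y''\to Y\to Y'\to Y''[1]$ with $Y'\in\cT'$ and $Y''\in\cT''$. Its image under $\sigma$ is of the same kind, so $f$ extends uniquely to an isomorphism of triangles.

(2) Let $\mu$ be a primitive $k$-th root of unity. The automorphism of $Y$ that is $\mu^i$ on the $i$-th summand is an isomorphism $(Y,f)\cong(Y,\mu f)$. Hence $[Y,f]=0$.

(3) The space $\Hom(E(n),E(m)[j])$ vanishes if $m<n$ or $j\neq0$, and it is $\CC$ if $m=n$ and $j=0$. The argument of (1) therefore reduces us to objects $\bigoplus_jM_j\otimes E(n)[j]$, with a single $n$ and vector spaces $M_j$. An equivariant structure on such an object is an automorphism of each $M_j$, which we put in triangular form.
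\end{proof}

For equivariant objects $(Y,f)$ and $(Z,f')$, we let $\sigma$ act on $\Hom^\bullet(Y,Z)$ by $h\mapsto f'\sigma(h)f^{-1}$. This action is semilinear with respect to the action of $\gamma$ on $R$. Set $D(q)=\det(1-q\gamma)$ and
\[
(Y,Z)=D(q)\sum_{n,j}(-1)^jq^n\,\Tr\bigl(\sigma^{-1}\mid\Hom(Y,Z(n)[j])\bigr)\in\CC((q)).
\]
Traces are additive in long exact sequences. So, for fixed $Z$, the rule $[Y]\mapsto(Y,Z)$ is a well-defined $A$-linear map on $K$. Since $\gamma$ is real and orthogonal, the graded trace of $\gamma^{\pm1}$ on $R$ is $1/D(q)$. Hence $(E,E)=1$ for every exceptional equivariant $E$. We set
\[
\tau_K([Y])=(Y,\one).
\]

\section{Towards the categorification of cyclotomic Hecke algebras}

We first construct a family of exceptional decompositions of $\cH$. Those that $\sigma$ preserves give bases of $K$ and the Hecke relations. We then study the form $\tau_K$, show that the parameters are cyclotomic, and finally identify $\tau_K$ with the canonical trace.

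\subsection{Decompositions}
For $x,y\in V$ and $w\in W$, set
\[
z_w(x,y)=\Span{x,wy}.
\]
Let $\Omega\subset X\times X$ be the set where these $|W|$ numbers are distinct, and let $\tO$ be its preimage in $\tX\times\tX$. In the coordinates $(x,\bar y)$, the complement of $\tO$ is a complex hypersurface. So $\tO$ meets every connected open set in a connected dense subset.

We call $p\in\tO$ \emph{generic} if the numbers $\re z_w(p)$ are distinct, and we then list $W$ by decreasing $\re z_w(p)$. A path in $\tO$ between generic points defines a braid on $|W|$ strands. We let this braid act on exceptional decompositions as follows. When two neighbours in the list change places, we apply the right mutation if they turn anticlockwise around each other, and the left mutation otherwise.

For a reflection $s$ we have
\begin{equation}\label{eq:diff}
z_w-z_{sw}=2\alpha_s(x)\overline{\alpha_s(wy)},\qquad z_w-z_{ws}=2\alpha_s(w^{-1}x)\overline{\alpha_s(y)}.
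\end{equation}
Hence, for generic $(x,y)\in C\times C$, the list refines the Bruhat order. The $\Span{\Delta_w}$, in this order, form an exceptional decomposition.

\begin{Proposition}\label{prop:family}
There are unique exceptional decompositions $\cD(p)=(\cA_w(p))_{w\in W}$, defined for generic $p\in\tO$ and listed as above, such that:
\begin{enumerate}
\item $\cA_w(p)=\Span{\Delta_w}$ for $p\in\tC\times\tC$;
\item the braid of every path in $\tO$ from $p$ to $p'$ takes $\cD(p)$ to $\cD(p')$.
\end{enumerate}
Moreover, for $a,b\in\widehat B$ with $aB=bB$, and for $t\in\mathbb R$,
\begin{equation}\label{eq:equiv}
\cD(ax,by)=F_a\,\cD(x,y)\,F_{b^{-1}},\qquad\cD(\rho_tx,\rho_ty)=\cD(x,y).
\end{equation}
\end{Proposition}

\begin{proof}
Call a point of $\tO$ \emph{real} if its image in $V\times V$ is real. Such a point is generic, and it can be written uniquely as $(ax,by)$ with $a,b\in B$ and $x,y\in\tC$. We define $\cD$ at real points by (1) and the first formula of \eqref{eq:equiv}.

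Call a path between real points \emph{good} if it satisfies (2). Good paths are closed under homotopy, composition and inversion. They are also closed under translation by $B\times B$, because translation does not change the unordered set $\{z_w\}$. So goodness depends only on the image of the path in $\Omega$. We show in three steps that all paths between real points are good.

\smallskip\noindent
\emph{Step 1: paths with $y$ constant.} We may assume that $y\in\tC$. The point $x$ moves in the complement of the complexified real hyperplanes $\Span{x,wy-w'y}=0$. Up to homotopy, a path between real points of such a complement is composed of paths inside real chambers and of small half-circles around one hyperplane, centred at a real point $x_0$ that lies on no other \cite{Sa}. The former have trivial braid.

Consider a half-circle. The points $wy$ lie on a sphere, so no three of them are collinear. Hence the numbers $z_w(x_0,y)$ coincide only in disjoint pairs, and the braid exchanges the two members of each pair. After a translation and possibly an inversion, there are two cases.

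In the first case, $x_0$ lies in $C$. The lists at both ends refine the Bruhat order, so the two members of each pair are incomparable. Their pieces are orthogonal in both directions, and either mutation simply exchanges them. The path is good.

In the second case, $x_0$ lies on the wall of some $s\in S$, and the path goes from $x\in\tC$ to $\bs x$. The pairs are the sets $\{w,sw\}$ with $w<sw$, and by \eqref{eq:diff} they turn anticlockwise. The subcategory $\Span{\one,F_\bs}=\Span{\one,B_s}$ is preserved by $F_{\bs^{\pm1}}$. So the right mutation of $(\Span{\Delta_w},\Span{F_\bs\Delta_w})$ is $(\Span{F_\bs\Delta_w},\Span{F_\bs F_\bs\Delta_w})$. The result is $F_\bs\cD(x,y)$, and the path is good.

\smallskip\noindent
\emph{Step 2: paths with $x$ constant.} The argument is the same. When $y$ goes to $\bs y$, the pairs $\{w,ws\}$ with $w<ws$ turn clockwise by \eqref{eq:diff}. The left mutation of $(\Span{\Delta_w},\Span{\Delta_wF_\bs})$ is $(\Span{\Delta_wF_{\bs^{-1}}},\Span{\Delta_w})$. The result is $\cD(x,y)F_{\bs^{-1}}$, as required.

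\smallskip\noindent
\emph{Step 3: arbitrary paths.} In the coordinates $(x,\bar y)$, the second projection $\Omega\to X$ is a smooth surjective morphism of smooth varieties with connected fibres. By \cite[Lemma 1.5]{No}, the sequence
\[
\pi_1(\text{fibre over }y_1)\longrightarrow\pi_1(\Omega)\longrightarrow\pi_1(X)
\]
is exact for $y_1$ in a dense Zariski open set. Choose such a $y_1$ that is real, and a real $x_1$ with $(x_1,y_1)\in\Omega$. The slice $x=x_1$ of $\Omega$ is a dense Zariski open subset of $X$, so its fundamental group maps onto $\pi_1(X)$. Thus $\pi_1(\Omega)$ is generated by loops in the two slices through $(x_1,y_1)$, and all loops at this point are good. Every real point $(x,y)$ of $\Omega$ is joined to $(x_1,y_1)$ by a good path: move $x$ slightly so that $(x,y_1)\in\Omega$, then move $y$, then move $x$. Hence all paths are good.

\smallskip
We now define $\cD(p)$ for any generic $p$ by transport from a real point. The result does not depend on the choices, and (2) holds. The first formula of \eqref{eq:equiv} holds on $\tC\times\tC$, also when $a=b=\phi$. It extends to all generic points by (2). The second formula holds because the $z_w$ are constant along $(\rho_tx,\rho_ty)$.
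\end{proof}

The points fixed by $\gamma$ up to scalars usually lie outside $\Omega$, so we need the behaviour of $\cD$ near an arbitrary point $p\in\tX\times\tX$. For a real number $\lambda$ different from all $\re z_w(p)$, set
\[
\cH^{>\lambda}(p)=\Span{\cA_w(p')\,:\,\re z_w(p)>\lambda},
\]
where $p'$ is generic and close to $p$. This does not depend on $p'$, since near $p$ no strand crosses the line $\re z=\lambda$. It is locally constant in $(p,\lambda)$.

On the diagonal we have $\re z_w(y,y)<z_1(y,y)$ for $w\neq1$. Since $\tX$ is connected, comparison with $y\in\tC$ gives
\begin{equation}\label{eq:diag}
\cH^{>\lambda}(y,y)=\Span\one\qquad\text{for $y\in\tX$ and $\lambda$ slightly smaller than }\Span{y,y}.
\end{equation}

We call $p$ \emph{separated} if $\re z_w(p)=\re z_{w'}(p)$ implies $z_w(p)=z_{w'}(p)$.

\begin{lem}\label{lem:orth}
Let $p\in\tX\times\tX$ be separated. Then $\cA_w(p')$ is the same for all generic $p'$ near $p$, and we denote it by $\cA_w(p)$. If $w\neq w'$ and $z_w(p)=z_{w'}(p)$, then $\cA_w(p)$ and $\cA_{w'}(p)$ are orthogonal in both directions.
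\end{lem}

\begin{proof}
Divide $W$ into \emph{clusters} according to the value of $z_w(p)$. Near $p$, only strands in the same cluster can cross. Write $p=(x,y)$, and choose a small $\xi\in V$ for which the numbers $\re\Span{\xi,wy}$ are distinct. The two paths
\[
t\longmapsto(x+\exp(\pm\pi\ii t)\xi,\,y),\qquad0\leq t\leq1,
\]
lie in $\tO$ and have the same endpoints. They rotate each cluster through the angle $\pm\pi$. By Proposition \ref{prop:family}, both half twists take the pieces $(\cA_1,\dots,\cA_k)$ of a cluster to the same sequence $(\cB_1,\dots,\cB_k)$. So both lines of \eqref{eq:half} hold. As there are no morphisms from later to earlier pieces $\cB_i$, we get
\[
\Hom^\bullet\bigl(\Span{\cA_1,\dots,\cA_{k-i}},\Span{\cA_{k-i+1},\dots,\cA_k}\bigr)=0\qquad\text{for all }i.
\]
Thus the pieces of a cluster are mutually orthogonal. Mutations among them only change their order, which proves the first claim.
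\end{proof}

The next lemma relates the pieces to Rouquier complexes.

\begin{lem}\label{lem:seg}
Let $p=(x,y)$ be separated, let $b\in B$, and set $w=\bar b$. Suppose that $z_w(p)\neq z_{w'}(p)$ for $w'\neq w$. Suppose also that the straight segment from $wy$ to $x$ lies in $X$ and lifts to a path from $by$ to $x$. Then the component of $F_b$ in $\cA_w(p)$ is an exceptional generator of this piece, and its components in all later pieces vanish.
\end{lem}

\begin{proof}
Move both ends of the segment slightly, keeping $y$ fixed, to obtain a path in $\tO$ with generic ends. At its start, $w$ is first in the list, and its piece is $\Span{F_b}$ by \eqref{eq:diag} and \eqref{eq:equiv}. So the assertion holds there.

Along the path, the $z_{w'}$ are affine functions of the time. After a small perturbation of these functions, which does not change the braid, their real parts cross one pair at a time. Each pair crosses at most once. Hence $w$ only ever moves to later positions.

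A crossing that does not involve $w$ changes neither the piece of $w$ nor the subcategory generated by the earlier pieces. A crossing that involves $w$ replaces a pair $(\cA,\cB)$, where $\cA$ is the piece of $w$, by $(\cB,\cA')$ or by $(\cB',\cA)$. The new component of $F_b$ is then the image of the old one under the equivalence $\cA\to\cA'$, or under the identity. In all cases the assertion is preserved.
\end{proof}

\subsection{Bases and Hecke relations}
We call $p=(x,y)\in\tX_\zeta\times\tX_\zeta$ \emph{admissible} if it satisfies two conditions:
\begin{itemize}
\item $\re z_w(p)=\re z_{w'}(p)$ only when $z_w=z_{w'}$ on all of $V_\zeta\times V_\zeta$;
\item for every $g\in G$, the segment from $gy$ to $x$ lies in $X_\zeta$.
\end{itemize}
Admissible points are dense in $\tX_\zeta\times\tX_\zeta$, and they are separated. For $g\in G$, the lift of the above segment that ends at $x$ starts at $b_gy$, for a unique $b_g\in B$. This element preserves $\tX_\zeta$, so it comes from $B(G)$.

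\begin{Proposition}\label{prop:basis}
Let $p$ be admissible.
\begin{enumerate}
\item $\sigma(\cA_w(p))=\cA_{\gamma w\gamma^{-1}}(p)$ for all $w\in W$.
\item For $g\in G$, the component $E_g$ of $F_{b_g}$ in $\cA_g(p)$ is an equivariant exceptional generator of this piece.
\item The families $([E_g])_{g\in G}$ and $(T_{b_g})_{g\in G}$ are $A$-bases of $K$. The $[E_g]$ with $\re z_g(p)>\lambda$ form a basis of $K[\cH^{>\lambda}(p)]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $\kappa=\rho_{-\theta}\bga$ act diagonally on $\tX\times\tX$. It fixes $p$, and $z_{\gamma w\gamma^{-1}}\circ\kappa=z_w$. By \eqref{eq:equiv}, we have $\cA_{\gamma w\gamma^{-1}}(\kappa p')=\sigma(\cA_w(p'))$ for generic $p'$. We take $p'$ near $p$ and apply Lemma \ref{lem:orth}.

Each orbit of $\gamma$ on $W$ lies in one cluster. By Lemma \ref{lem:orth} we may list the pieces orbit by orbit, and each orbit generates a $\sigma$-stable orthogonal direct sum. The orbits of length one are the elements of $G$.

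(2) Suppose that $z_w(p)=z_g(p)$, where $g\in G$. Then $z_w=z_g$ on $V_\zeta\times V_\zeta$. Evaluating at $(gy,y)$ gives $\Span{gy,wy}=\Span{y,y}$. So $wy=gy$, and hence $w=g$. Thus Lemma \ref{lem:seg} applies to $b_g$. The component is equivariant by Lemma \ref{lem:dev}(1).

(3) By Lemma \ref{lem:dev}, an orbit of length greater than one contributes nothing to $K$, and the orbit $\{g\}$ contributes $A[E_g]$. This proves both spanning statements for the $[E_g]$. The matrix $((E_g,E_{g'}))_{g,g'}$ is unitriangular, so the $[E_g]$ are linearly independent. By Lemma \ref{lem:seg}, the matrix expressing the $T_{b_g}$ in this basis is unitriangular too.
\end{proof}

\begin{Proposition}\label{prop:hecke}
There are monic polynomials $P_r\in A[t]$ of degree $e_r$, with invertible constant terms, such that $b\mapsto T_b$ induces an isomorphism
\[
A[B(G)]\big/\bigl(P_r(\br)\bigr)_r\;\cong\;K.
\]
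\end{Proposition}

\begin{proof}
Let $x_0\in V_\zeta$ lie on the hyperplane of $r$ and on no other reflecting hyperplane of $G$. Let $W_{x_0}$ be its stabiliser in $W$, so that $G\cap W_{x_0}=\Span r$. The function $w\mapsto\re z_w(x_0,x_0)$ attains its maximum exactly on $W_{x_0}$. So there are a number $\lambda$ and a small ball $U\subset V$ around $x_0$ such that, on $U\times U$, we have $\re z_w>\lambda$ for $w\in W_{x_0}$ and $\re z_w<\lambda$ for all other $w$.

Let $\widetilde U$ be a component of the preimage of $U\cap X$ that meets $\tX_\zeta$. The subcategory $\cT=\cH^{>\lambda}(p)$ is the same for all $p\in\widetilde U\times\widetilde U$. By \eqref{eq:diag}, it contains $\one$.

Up to conjugacy, $\br$ is given by the path $x_0+\exp(2\pi\ii t/e_r)\xi$, $0\leq t\leq1$, lifted to $\widetilde U\cap\tX_\zeta$. Here $\xi\in V_\zeta$ is small and orthogonal to the hyperplane of $r$. Thus $\br\widetilde U=\widetilde U$, and \eqref{eq:equiv} gives $F_\br\cT=\cT$.

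Now choose $p\in\widetilde U\times\widetilde U$ admissible. By Proposition \ref{prop:basis}, the module $K[\cT]$ is free of rank $e_r$. It contains $1$, and multiplication by $T_\br$ is an automorphism of it. Let $P_r$ be the characteristic polynomial of this automorphism. Then $P_r(T_\br)=P_r(T_\br)\cdot1=0$.

The map in the statement is therefore defined. It is surjective because the $T_{b_g}$ span $K$. We extend scalars to a finite free extension of $A$ over which all $P_r$ split. Both sides then become free of rank $|G|$, the left-hand side by Theorem \ref{thm:known}(1). So the map is an isomorphism.
\end{proof}

We record a by-product of this description of $\br$. Suppose that $W_{x_0}$ is conjugate to the standard parabolic subgroup $W_I$. The stabiliser of $\widetilde U$ in $B$ is then conjugate to $B_I$ (see \cite[\S2.D]{BMR}), and the loop $x_0+\exp(2\pi\ii t)\xi$ is its full twist. Hence
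\begin{equation}\label{eq:root}
\br\text{ is conjugate in $B$ to an $e_r$-th root of $\bpi_I$ in $B_I$.}
\end{equation}

\subsection{The Gram matrix}
From now on we fix an admissible point close to the diagonal, so that $b_1=1$. Let ${}^\perp\one$ consist of the objects $Y$ with $\Hom^\bullet(Y,\one)=0$, and let $\one^\perp$ consist of those with $\Hom^\bullet(\one,Y)=0$. By Lemma \ref{lem:dev},
\begin{equation}\label{eq:split}
K=A\cdot1+K[{}^\perp\one]=A\cdot1+K[\one^\perp].
\end{equation}
We have $\tau_K(1)=1$, and $\tau_K$ vanishes on $K[{}^\perp\one]$. So $\tau_K$ takes values in $A$.

\subsubsection{Symmetry and determinant}

\begin{Proposition}\label{prop:sym}
The map $\tau_K$ is a symmetrising trace on $K$.
\end{Proposition}

\begin{proof}
Conjugation by $F_b$ preserves ${}^\perp\one$. So \eqref{eq:split} gives $\tau_K(T_bhT_b^{-1})=\tau_K(h)$ for $b\in B(G)$ and $h\in K$. As the $T_b$ span $K$, the map $\tau_K$ is a trace.

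Soergel bimodules have duals, and hence so do the objects of $\cH$. Let $E_g^\vee$ be the dual of $E_g$ with $\Hom^\bullet(YE_g^\vee,\one)\cong\Hom^\bullet(Y,E_g)$. Since $\sigma$ is monoidal, $E_g^\vee$ has an equivariant structure. If $g$ comes later than $g'$, then $\Hom^\bullet(E_gE_{g'}^\vee,\one)=0$. If $g=g'$, this is a free $R$-module on one generator with $n=j=0$. Hence the matrix $\bigl(\tau_K([E_g][E_{g'}^\vee])\bigr)_{g,g'}$ is triangular, with diagonal entries in $\CC^\times$. It is the product of the Gram matrix of the basis $([E_g])$ and another matrix over $A$. So the Gram determinant is a unit.
\end{proof}

\subsubsection{Duality}

\begin{lem}\label{lem:roots}
For $b\in B(G)$, the eigenvalues of $\sigma$ on $\Hom^\bullet(F_b,\one)$ are $d$-th roots of unity.
\end{lem}

\begin{proof}
Let $\psi$ be conjugation by $F_{\bpi}$. Every $F_b$ with $b\in B$ is canonically $\psi$-equivariant. Since $\bga^d=\bpi^{d\theta}$, it suffices to show that $1$ is the only eigenvalue of $\psi$ on $\Hom^\bullet(F_b,\one)$, for all $b\in B$.

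Let $Q$ be the cone of $\alpha_s\colon\one\to\one(1)$. The identity of $B_s(1)$ defines a morphism $F_\bs\to F_{\bs^{-1}}(1)$, whose cone is also isomorphic to $Q$. The functor $\psi$ does not change cohomology, and morphisms $\one\to\one(1)$ and $F_\bs\to F_{\bs^{-1}}(1)$ are determined by their effect on cohomology. So both of our morphisms are $\psi$-equivariant. Each of the two triangles then gives an isomorphism $\psi(Q)\to Q$, which is the identity on $H^0(Q)=(R/\alpha_sR)(1)$. As $\End(Q)=\CC$, these two isomorphisms agree.

Now tensor both triangles with $F_a$ on the left and $F_c$ on the right, where $a,c\in B$. Suppose that the claim holds for $ac$. The long exact sequences show that it holds for $a\bs c$ if and only if it holds for $a\bs^{-1}c$.

We argue by induction on the length of a word for $b$. By the above, we may change the sign of any letter, so we take the word to be positive. If it is not reduced in $W$, braid relations turn it into a word containing $\bs\bs$; we change one sign and cancel. If it is reduced and not empty, then $\Hom^\bullet(F_b,\one)=0$ by \eqref{eq:LW}. Finally, $\psi$ acts trivially on $\Hom^\bullet(\one,\one)=R$.
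\end{proof}

The next proof uses a form of the known fact that the full twist is an inverse Serre functor \cite{BBM}. We derive what we need from Proposition \ref{prop:family}.

\begin{Proposition}\label{prop:dual}
The element $\tau_K(T_{\bpi})$ is a unit of $A$, and $\tau_K$ satisfies \eqref{eq:dual}.
\end{Proposition}

\begin{proof}
Take a generic $(x,y)\in\tC\times\tC$, and write $\cD(\rho_{1/2}x,y)=(\cB_1,\dots,\cB_N)$. It is obtained from $\cD(x,y)$ by a half twist of right mutations. It is obtained from $\cD(\rho_1x,y)=F_{\bpi}\cD(x,y)$ by a half twist of left mutations. By \eqref{eq:half}, we have $\Span{\cB_1,\dots,\cB_{N-1}}={}^\perp\one$ and $\cB_N=\Span{F_{\bpi}}$. Hence $F_{\bpi}\one^\perp={}^\perp\one$.

The formula
\[
\tau'([Y])=D(q^{-1})\sum_{n,j}(-1)^jq^{-n}\,\Tr\bigl(\sigma\mid\Hom(\one,Y(n)[j])\bigr)
\]
defines an $A$-linear map on $K$. It vanishes on $K[\one^\perp]$, and $\tau'(1)=1$. The map $h\mapsto\tau_K(T_{\bpi}h)$ also vanishes on $K[\one^\perp]$. By \eqref{eq:split},
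\[
\tau_K(T_{\bpi}h)=\tau_K(T_{\bpi})\,\tau'(h),\qquad\text{with }\tau'(h)\in A.
\]
Taking $h=T_{\bpi}^{-1}$, we see that $\tau_K(T_{\bpi})$ is a unit. Tensoring with $F_b$ identifies $\Hom^\bullet(F_{b^{-1}},\one)$ with $\Hom^\bullet(\one,F_b)$ equivariantly. By Lemma \ref{lem:roots}, the traces of $\sigma$ and $\sigma^{-1}$ on each graded part are complex conjugate. So $\tau'(T_b)=\tau_K(T_{b^{-1}})^*$.
\end{proof}

\subsubsection{Specialisation}

\begin{Proposition}\label{prop:spec}
There is an algebra homomorphism $K\to A$ with $T_b\mapsto1$ for all $b$. Moreover, $T_b\mapsto\bar b$ defines an isomorphism $K/(q-\zeta)K\cong\CC G$, under which $\tau_K$ becomes $g\mapsto\delta_{1g}$.
\end{Proposition}

\begin{proof}
We have $H^j(\sigma Y)=R_\gamma H^j(Y)R_{\gamma^{-1}}$, which is $H^j(Y)$ as a graded vector space. So an equivariant structure $f$ acts on $H^j(Y)$. The rule
\[
[Y,f]\longmapsto D(q^{-1})\sum_{n,j}(-1)^jq^{-n}\,\Tr\bigl(f\mid H^j(Y)_n\bigr)
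\]
is $A$-linear on $K$. For $Y=F_b$, the map $f$ acts on $H^0(F_b)=R_{\bar b}$ as $\gamma$ acts on $R$. So every $T_b$ is sent to $1$, and the first claim follows.

Let $b\in B(G)$ with $g=\bar b\neq1$. Comparing left and right multiplication on $F_b$ and on $\one$, we see that $h-g(h)$ kills $\Hom^\bullet(F_b,\one)$ for all $h\in R$. So this is a finitely generated module over $\CC[V^g]$. The subspace $V^g$ is $\gamma$-stable and defined over $\mathbb R$. By the Koszul complex, the graded trace of $\sigma^{-1}$ on this module is a Laurent polynomial divided by $\det(1-q\gamma\mid V^g)$. Hence $\tau_K(T_b)$ is divisible by $\det(1-q\gamma\mid V/V^g)$. Since $V_\zeta\not\subseteq V^g$, both $\zeta$ and $\zeta^{-1}$ are eigenvalues of $\gamma$ on $V/V^g$. So $\tau_K(T_b)$ vanishes at $q=\zeta$.

We now work modulo $q-\zeta$, where $\tau_K$ remains non-degenerate. If $\bar b=1$, then $T_b-\tau_K(T_b)$ is orthogonal to every $T_{b_g}$, by what we have just shown and because $b_1=1$. So $T_b$ is a scalar, and this scalar is $1$ by the first claim. Thus $K/(q-\zeta)K$ is a quotient of $\CC G$ of dimension $|G|$.
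\end{proof}

In particular, $P_r$ specialises to $t^{e_r}-1$ at $q=\zeta$.

\subsection{The parameters}
For $Y\in\cH$, let $\|Y\|$ be the total number of indecomposable summands in the terms of a minimal complex for $Y$. This number is subadditive on triangles, and $\|YZ\|\leq c\,\|Y\|\,\|Z\|$ for a constant $c$. The next lemma rests on the action of the full twist on cells, as studied in \cite{EH}.

\begin{lem}\label{lem:growth}
For $I\subseteq S$, the number $\|F_{\bpi_I^k}\|$ is bounded by a polynomial in $k\geq0$.
\end{lem}

\begin{proof}
Replacing $W$ by $W_I$, we may assume that $I=S$. Up to shifts, $B_s$ is the cone of a non-zero element of the one-dimensional space $\Hom(R(1),F_\bs[1])$. Conjugation by $F_{\bpi}$ fixes $F_\bs$ up to isomorphism, so it fixes $B_s$ too. By induction and the Krull--Schmidt property, $F_{\bpi}B_w\cong B_wF_{\bpi}$ for all $w\in W$.

Write $w'\leq_Lw$ if a shift of $B_{w'}$ is a summand of some $B_uB_w$. Let $\Gamma$ be an equivalence class of this preorder, that is, a left cell. Consider the corresponding cell $2$-representation of Soergel bimodules over the coinvariant algebra. It is the category of projective modules over a finite-dimensional algebra. Its indecomposable objects are the images of the $B_w$ with $w\in\Gamma$, and the bimodules strictly below $\Gamma$ map to zero. Soergel bimodules act on all modules over this algebra by exact functors.

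We use the following theorem of \cite{KMMZ}: for $u$ in the two-sided cell of $\Gamma$, the functor $B_u$ sends every module to a projective module. By transitivity, each indecomposable projective $P$ is a summand of $B_uP'$, for some such $u$ and some projective $P'$. The complex $F_{\bpi}B_uP'\cong B_u(F_{\bpi}P')$ has projective cohomology, so it is homotopy equivalent to its cohomology. The same then holds for its summand $F_{\bpi}P$. This summand is indecomposable because $F_{\bpi}$ is invertible. So it is a single indecomposable projective, placed in one degree.

The image of a minimal complex in the cell representation is minimal, since endomorphisms of non-zero degree become nilpotent there. Therefore, for $w\in\Gamma$, the minimal complex of $F_{\bpi}B_w$ has exactly one summand indexed by $\Gamma$, and all others are strictly below $\Gamma$. Let $\mathsf M$ be the matrix whose column $w$ counts these summands. It is block triangular, and each diagonal block has column sums equal to $1$. So its powers grow polynomially. By subadditivity, $\|F_{\bpi^k}B_w\|$ is at most the sum of column $w$ of $\mathsf M^k$.
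\end{proof}

\begin{Proposition}\label{prop:cyclo}
The algebra $K$ is a $\zeta$-cyclotomic Hecke algebra of $G$.
\end{Proposition}

\begin{proof}
Fix $r$, and write $e=e_r$ and $P=P_r$. Let $\mathcal O=\ZZ[\exp(2\pi\ii/d)][q^{\pm1}]$. For $k\geq0$, set
\[
c_k=\bigl(\tau_K(T_{b_g}T_\br^k)\bigr)_{g\in G}.
\]
By Proposition \ref{prop:sym}, these are the coordinates of $T_\br^k$ in a basis of $K$. By Lemma \ref{lem:roots}, they lie in $\mathcal O$. By Proposition \ref{prop:spec}, the vectors $c_0,\dots,c_{e-1}$ are linearly independent at $q=\zeta$, and hence at all but finitely many values of $q$. So $P$ is the minimal polynomial of the recurrent sequence $(c_k)$, both generically and at each of those values. In particular, its coefficients lie in the fraction field of $\mathcal O$.

As $\mathcal O$ is Noetherian, some $c_k$ is an $\mathcal O$-linear combination of its predecessors. So $P$ divides a monic polynomial over $\mathcal O$. As $\mathcal O$ is integrally closed, $P\in\mathcal O[t]$.

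By \eqref{eq:root} and Lemma \ref{lem:growth}, a minimal complex for $F_{b_g\br^k}$ has polynomially many summands, and their grading shifts are $O(k)$. Hence the dimension of $\bigoplus_j\Hom(F_{b_g\br^k},\one(n)[j])$ is bounded by a polynomial in $k+|n|$. By the recurrence, the exponents of $q$ in $c_k$ are $O(k)$. Using Lemma \ref{lem:roots}, we conclude that each entry of $c_k$ is a sum of polynomially many terms $\mu q^n$, with $\mu$ a root of unity.

Now let $\omega$ be a root of unity at which $c_0,\dots,c_{e-1}$ are independent. Every Galois conjugate of the sequence $(c_k(\omega))$ grows at most polynomially. So the roots of $P|_{q=\omega}$ are non-zero algebraic integers, all of whose conjugates have absolute value at most $1$. By Kronecker's theorem, they are roots of unity.

Every irreducible component of the curve $P(q,t)=0$ in $(\CC^\times)^2$ maps onto the first factor. It therefore contains infinitely many points of finite order. By the theorem of Ihara, Serre and Tate \cite{La}, it is a translate of a subtorus by a point of finite order. So each root of $P$ is a constant times a rational power of $\zeta^{-1}q$. Setting $q=\zeta$ shows that these constants are the $e$ distinct $e$-th roots of unity.
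\end{proof}

\begin{ex}\label{ex}
We take $(W\phi,\zeta)$ from Table \ref{t1}. Let $G$ be one of $G_4$, $G_{20}$, $G_{25}$, $G_{32}$, and set $e=3$. Alternatively, let $G$ be one of $G_{12}$, $G_{22}$, $G_{31}$, and set $e=2$. In each case $G$ has a single orbit of hyperplanes, with $e_r=e$, and $W$ has $e$ times as many hyperplanes as $G$. So $W_{x_0}$ has $e$ reflections and an element of order $e$. It is of type $A_2$ if $e=3$, and of type $A_1\times A_1$ if $e=2$. By \eqref{eq:root}, the braid $\br$ is conjugate to $\bs_1\bs_2$, where $I=\{s_1,s_2\}$.

By \eqref{eq:LW}, we have $\tau_K(T_\br^k)=0$ for $0<k<e$. For $k=2$, we use that $(\bs_1\bs_2)^2=(\bs_1\bs_2\bs_1)\bs_2$. Applying $\tau_K$ to $T_\br^{-1}P_r(T_\br)=0$, we find that $\tau_K(T_\br^{-1})$ is the sum of the inverses of the roots of $P_r$.

On the other hand, $\Hom^\bullet(\one,F_{\bs_1}F_{\bs_2})$ is the cohomology of the Koszul complex of $\alpha_{s_1},\alpha_{s_2}$. So $\Hom^\bullet(F_{\br^{-1}},\one)\cong\CC[V^r]$, with generator at $(n,j)=(-2,2)$. This gives
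\[
\tau_K(T_\br^{-1})=\mu\,q^{-2}(1-\zeta q)(1-\zeta^{-1}q),\qquad\mu\in\CC^\times.
\]
The right-hand side is $\mu(1+q^{-1}+q^{-2})$ if $e=3$, and $\mu(1+q^{-2})$ if $e=2$. The $e$ roots of $P_r$ are monomials, and one of them is $1$ by Proposition \ref{prop:spec}. Hence $\mu=1$, and the Hecke relations are
\[
\begin{array}{l|l}
G&P_r(t)\\ \hline
G_4,\ G_{20},\ G_{25},\ G_{32}&(t-1)(t-q)(t-q^2)\\
G_{12},\ G_{22},\ G_{31}&(t-1)(t-q^2).
\end{array}
\]
\end{ex}

\subsection{Conclusion}
We have shown that $K$ is a $\zeta$-cyclotomic Hecke algebra, and that $\tau_K$ has the three properties that characterise the canonical trace of the generic algebra. It remains to check that they still characterise it after specialisation. We adapt the uniqueness argument of \cite[\S2.1]{BMM}.

\begin{Proposition}\label{prop:can}
The map $\tau_K$ is the canonical trace of $K$.
\end{Proposition}

\begin{proof}
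We extend scalars to $A'=\CC[v^{\pm1}]$, where $v^M=\zeta^{-1}q$, and we set $v^*=v^{-1}$. For $M$ sufficiently divisible, $K'=A'\otimes_AK$ is a specialisation of $H(G)$, compatibly with $*$. At $v=1$ it becomes $\CC G$. By Tits' deformation theorem and Theorem \ref{thm:known}(2), we may assume that its irreducible characters $\chi$ take values in $A'$. They specialise bijectively to those of $G$.

The rule $T_b^\dagger=T_b^{-1}$ defines a $*$-semilinear anti-automorphism of $K'$. We have $\chi(h^\dagger)^*=\chi(h)$, since both sides are irreducible characters with the same specialisation at $v=1$.

Both $\tau_K$ and the canonical trace $\tau$ are symmetrising traces on $K'$. So $\tau_K(h)=\tau(ch)$ for a central unit $c$. By \eqref{eq:dual} and linearity, $\tau(h^\dagger)^*=\tau(hT_{\bpi})/\tau(T_{\bpi})$. By Proposition \ref{prop:dual}, the same identity holds for $\tau_K$. Comparing the two gives
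\[
c^\dagger=\frac{\tau(T_{\bpi})}{\tau_K(T_{\bpi})}\,c.
\]
On the representation with character $\chi$, the element $c$ acts by a unit $\mu_\chi v^{m_\chi}$ of $A'$, and $c^\dagger$ acts by $\bar\mu_\chi v^{-m_\chi}$. So $m_\chi$ does not depend on $\chi$. By Proposition \ref{prop:spec}, the element $c$ specialises to $1$ at $v=1$, so $\mu_\chi=1$. Hence $c$ is a scalar. Finally, \eqref{eq:dual} with $b=1$ gives $\tau(1)=1=\tau_K(1)$. Thus $c=1$.
\end{proof}

Propositions \ref{prop:hecke}, \ref{prop:cyclo} and \ref{prop:can} together prove Theorem \ref{thm:intro}, which we restate in the notation of this section.

\begin{Theorem}\label{thm:main}
Let $W$ be a finite Coxeter group, let $\gamma\in W\phi$ be $\zeta$-regular, and let $G=C_W(\gamma)$. The map $b\mapsto[F_b]$ induces an isomorphism from a $\zeta$-cyclotomic Hecke algebra of $G$ onto $K(\cH,\sigma)$. It takes the canonical symmetrising trace to $[Y]\mapsto(Y,\one)$.
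\end{Theorem}

The canonical traces of $G$ and of $W$ are thus computed on the same vector spaces. This has a consequence that can be stated without any category. Let $\tau_W$ be the standard trace of the Iwahori--Hecke algebra of $W$ with relations $(T_\bs-1)(T_\bs+q)=0$.

\begin{cor}
Suppose that $d$ is a prime power. For every $b\in B(G)$, the canonical trace of $T_b\in K$ lies in $\ZZ[\exp(2\pi\ii/d)][q^{\pm1}]$, and it is congruent to $\tau_W(T_b)$ modulo $1-\exp(2\pi\ii/d)$.
\end{cor}

\begin{proof}
Modulo this element, all $d$-th roots of unity are congruent to $1$. By Lemma \ref{lem:roots}, the formula for $(F_b,\one)$ reduces to the same formula with $\gamma$ and $\sigma$ replaced by the identity. By \eqref{eq:LW}, that formula computes $\tau_W(T_b)$.
\end{proof}

\end{document}
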